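\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{fullpage}

\newcommand{\mc}{\mathcal}
\newcommand{\mb}{\mathbb}
\newcommand{\eps}{\varepsilon}
\newcommand{\dra}{\dashrightarrow}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\dv}{div}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{standing-hypothesis}[equation]{Standing Hypothesis}
\newtheorem{example}[equation]{Example}
\newtheorem{question}[equation]{Question}

\begin{document}
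\title[The Dixmier-Moeglin equivalence over an arbitrary field]{The Dixmier-Moeglin equivalence for twisted homogeneous coordinate rings over an arbitrary field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\sigma$ be an automorphism of a projective scheme $X$ over a field $k$, and let $\mc{L}$ be a $\sigma$-ample invertible sheaf. We prove that $B(X,\mc{L},\sigma)$ satisfies the Dixmier-Moeglin equivalence, with no restriction on $\dim X$ or on $k$. The proof rests on a structure theorem valid in every characteristic: up to finite index, a group of quasi-unipotent automorphisms of a projective variety preserves a tower of fibrations, with an invariant ample class on each generic fiber. As a consequence, the points with dense orbit under such a group form an open set.
\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be a noetherian algebra over a field $k$. The primitive ideals of $A$ are usually much easier to find than its simple modules, provided that one has a way to recognize them in $\spec A$. For enveloping algebras, Dixmier and Moeglin gave two such tests. A prime $P$ is \emph{locally closed} if it differs from the intersection of the primes strictly containing it, and \emph{rational} if the Goldie quotient ring of $A/P$ has center algebraic over $k$. One says that $A$ satisfies the \emph{Dixmier-Moeglin (DM)-equivalence} if its primitive, locally closed and rational primes coincide.

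Bell, Rogalski and Sierra \cite{BRS} studied this property for the twisted homogeneous coordinate rings
\[
B(X,\mc{L},\sigma)=\bigoplus_{n\ge0}H^0(X,\mc{L}_n),\qquad \mc{L}_n=\mc{L}\otimes\sigma^*\mc{L}\otimes\dots\otimes(\sigma^{n-1})^*\mc{L}.
\]
Here $\sigma$ is an automorphism of a projective $k$-scheme $X$, and $\mc{L}$ is \emph{$\sigma$-ample}: for each coherent $\mc{F}$, the sheaf $\mc{F}\otimes\mc{L}_n$ has no higher cohomology for $n\gg0$. They proved the DM-equivalence when $\dim X\le2$ and $k$ is uncountable, algebraically closed and of characteristic $0$ \cite[Theorem 1.1(1)]{BRS}. Our main theorem removes all four hypotheses.

\begin{theorem}\label{main}
{\rm [Theorem~\ref{DM-thm}]} Let $k$ be any field, let $X$ be a projective $k$-scheme with automorphism $\sigma$, and let $\mc{L}$ be $\sigma$-ample. Then $B(X,\mc{L},\sigma)$ satisfies the Dixmier-Moeglin equivalence.
\end{theorem}

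In particular, \cite[Conjecture 8.5]{BRS} holds in every characteristic. The earlier cases known to us are those of surfaces \cite{BRS,Xi}, of automorphisms lying in an algebraic group \cite{BRS}, and of abelian varieties in characteristic $0$ \cite{BGh}; see also \cite{KM} for isotrivial systems. We do not settle the corresponding problem for skew-Laurent rings, the subject of \cite[Theorem 1.1(2)]{BRS}; see Question~\ref{question}.

An automorphism is \emph{quasi-unipotent} if its eigenvalues on $N^1(X)$ are roots of unity. By \cite[Theorem 1.2]{Ke}, this is the condition for a $\sigma$-ample sheaf to exist. Theorem~\ref{main} comes from the following geometric result, which applies to arbitrary groups of such automorphisms.

\begin{theorem}\label{main-geom}
{\rm [Theorem~\ref{tower-thm}, Theorem~\ref{open-thm}]} Let $X$ be a normal projective variety over an uncountable algebraically closed field $k$ of any characteristic, and let $\Gamma$ be a group of quasi-unipotent automorphisms of $X$.
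\begin{enumerate}
\item After passing to a subgroup of finite index, there are normal projective $\Gamma$-varieties and equivariant dominant rational maps
\[
X=X_0\dra X_1\dra\cdots\dra X_s=\spec k
\]
such that $\Gamma$ fixes the numerical class of an ample divisor of $X_i$ on the generic fiber of $X_i\dra X_{i+1}$.
\item The set of points of $X$ whose $\Gamma$-orbit is Zariski dense is open.
\end{enumerate}
\end{theorem}

For one automorphism of a surface, part (1) is the existence of the invariant fibration of Gizatullin \cite{Gi}. In higher dimension much is known about the numerical behavior of quasi-unipotent automorphisms (see \cite{HJ} and its references), and the difficulty is to turn numerical information into fibrations. Our proof uses neither the minimal model program nor resolution of singularities beyond surfaces.

We now outline the paper. The classes $(\sigma^j)^*H$, for $H$ ample, have a nef leading term $\delta$, and our aim is to cover $X$ by curves on which $\delta$ vanishes. Section~\ref{growth-sec} sets this up, allowing $\sigma$ to be semilinear so that we can pass to generic fibers. Section~\ref{wronskian-sec} uses Wronskians to replace the differentiation lemma of Ein, K\"uchle and Lazarsfeld \cite{EKL}, which needs characteristic $0$. This lets us extract fibrations from base loci, in the manner of Nakamaye, Hwang--Keum and Ambro--Ito; see \cite{AI}.

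In Section~\ref{divisor-sec} we construct almost invariant divisors of bounded volume, and find the desired curves when their Seshadri constants tend to zero. We use a Wronskian of weight vectors on a projective bundle over $X\times X$, estimated at the diagonal. This device is due to the recent work on canonical nonvanishing over $\mb{C}$; see \cite{NV1,NV2}, and compare \cite{OA}. No result of those papers is assumed. Section~\ref{orbit-sec} treats the opposite case by a zero estimate in the style of \cite{Ph}, applied on $X\times X$. The role of this product is suggested by \cite{BMS}.

Section~\ref{tower-sec} combines the two cases and proves Theorem~\ref{main-geom}. The passage from a tower to open orbits is a geometric form of the binding group arguments of \cite{BLM,KM}. Section~\ref{summary-sec} contains the ring theory and some examples.

\section{Growth and fibrations}\label{growth-sec}

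\begin{standing-hypothesis}
In Sections~\ref{growth-sec}--\ref{tower-sec}, $k$ is an uncountable algebraically closed field of arbitrary characteristic.
\end{standing-hypothesis}

Varieties are integral. Points, sections and subvarieties may be defined over an algebraically closed extension $\Omega$ of $k$ of infinite transcendence degree. A point of a $k$-variety is \emph{generic} if it lies on no proper subvariety defined over $k$. A generic point of an $\Omega$-variety is taken over a field of definition of the data at hand.

\begin{definition}
A \emph{system} is a normal projective $k$-variety $X$ of dimension $d\ge1$, with a scheme automorphism $\sigma$ lying over an automorphism of $k$, such that
\begin{enumerate}
\item $\sigma^*$ is quasi-unipotent on $N^1(X)$, and
\item some ample $H$ lies in a finitely generated $\sigma^*$-stable subgroup of $\Pic X$.
\end{enumerate}
\end{definition}

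Condition (2) is automatic if $\sigma$ is $k$-linear, because the N\'eron--Severi group is finitely generated and endomorphisms of the abelian variety $\Pic^0(X)_{\rm red}$ are integral over $\mb{Z}$.

We replace $\sigma$ by a power whenever convenient, so assume that $\sigma^*$ is unipotent. Put $N=\log\sigma^*$ and $H_j=(\sigma^j)^*H$. Then
\[
H_j\equiv\sum_{i=0}^q\frac{j^i}{i!}N^iH,\qquad \delta:=N^qH\not\equiv0 .
\]
We call $q$ the \emph{index}. Letting $j\to\pm\infty$ shows that $\delta$ is nef and $q$ is even. A curve $\gamma$ is \emph{null} if $\delta\cdot\gamma=0$, and $X$ is \emph{null-covered} if a generic point lies on a null curve. These notions do not depend on $H$, since any two ample classes bound each other up to constants.

Quasi-unipotence is equivalent to polynomial growth of $H_j\cdot H^{d-1}$, and $q$ is the degree of growth. So quasi-unipotence passes to invariant subvarieties and to equivariant images. By Kodaira's lemma, it and the index are unchanged by equivariant birational morphisms.

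A \emph{fibration} on a variety $X$ is a field $k\subseteq E\subseteq k(X)$ which is algebraically closed in $k(X)$. Its generic fiber, taken closed in $X\otimes_kE$, is geometrically irreducible. We write $X/E$ for the normalization of the reduced geometric generic fiber. If $X$ is a system and $E\ne k(X)$ is $\sigma$-stable, then extending $\sigma$ to $\overline E$ makes $X/E$ a system over $\overline E$.

\begin{lemma}\label{fibration-lem}
Let $X$ be a system with $\sigma$ $k$-linear, and let $E\neq k(X)$ be a $\sigma$-stable fibration.
\begin{enumerate}
\item There is a normal projective model $C$ of $E$ on which every automorphism of $X$ preserving $E$ acts regularly. These automorphisms also act on the normalized graph $X'$ of $X\dra C$.
\item If $X/E$ is null-covered, there is a $\sigma$-stable fibration $E\subsetneq E^+\subsetneq k(X)$ such that $X/E^+$ has smaller index than $X/E$. It depends only on $E$ and on the set of null curves of $X/E$.
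\end{enumerate}
\end{lemma}

\begin{proof}
(1) The generic fiber is an $E$-point of the Hilbert scheme of $X$. Let $C_0$ be its closure. The universal family over $C_0$ dominates $X$, so $E$ is finite over $k(C_0)$. Take for $C$ the normalization of $C_0$ in $E$.

(2) We use the nef reduction theorem \cite{B+}, \cite[Theorem 2.9]{CTX}. For a nef class on a normal projective variety over an uncountable algebraically closed field, it gives an almost regular fibration on whose very general fiber the class is numerically trivial. A curve through a very general point is contracted exactly when the class has degree zero on it. Apply this to $\delta$ on $X/E$. The resulting subfield is stable under $\sigma$ and $\operatorname{Aut}(\overline E/E)$, so it is algebraic over its intersection $E^+$ with $k(X)$. The fiber $X/E^+$ has positive dimension, and $\delta$ is numerically trivial on it.
\end{proof}

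\section{Wronskians and multiplicities}\label{wronskian-sec}

In this section $Y$ is a normal projective $k$-variety of dimension $e$, and $D$ is a Weil $\mb{Q}$-divisor defined over $k$. Let $|D|$ be the set of effective $\mb{Q}$-divisors over $\Omega$ which are $\mb{Q}$-linearly equivalent to $D$. We write $D\le D'$ if $|D'-D|\neq\emptyset$, and say that $D\le D'$ \emph{at $y$} if some member of $|D'-D|$ misses $y$. For generic $y$ these are the same. Numerical parameters are rational, and $\ell$ always denotes a sufficiently large and divisible integer.

For a smooth point $y$, let $\eps(D,y)$ be the supremum of the $t$ such that $H^0(\ell D)$ generates $t\ell$-jets at $y$. Write $\eps(D)$ for its value at a generic point. Intersect the supports of all $G\in|D|$ with $\mult_yG\ge t$ (obtaining $Y$ if there are none), and let $Z(D,t,y)$ be the union of the components through $y$. This set increases with $t$.

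Suppose $\eps(D,y)>0$. The Stein factorization of the map given by $H^0(\ell D)$ is a birational model $Y_\ell$, isomorphic to $Y$ near $y$. It carries an ample $\mb{Q}$-divisor $M_\ell$, the moving part divided by $\ell$. Put $\vol(D)=\sup M_\ell^e$. The Seshadri constant of an ample divisor at a smooth point is computed by jets, in any characteristic \cite[Theorem 5.1.17]{Lz}, \cite{MS}. Hence $\eps(D,y)$ is the supremum of the Seshadri constants of the $M_\ell$ at $y$. We record three standard consequences.

\begin{lemma}\label{seshadri-lem}
Suppose that $\eps(D,y)>0$.
\begin{enumerate}
\item If $t>\eps(D,y)$, then $\dim Z(D,t,y)>0$.
\item $\eps(D,y)^e\le\vol(D)$, and $\eps(D,y)^{e-1}\mult_yG\le\vol(D)$ for all $G\in|D|$.
\item Let $W_1,\dots,W_h$ be distinct components, of codimension $b$, of the intersection of the supports of some members of $|D|$. Suppose that these members have multiplicity at least $\theta$ along every $W_i$, and that every $W_i$ contains a smooth point of $Y$ where $\eps(D,\cdot)>\eps>0$. Then $h\theta^b\eps^{e-b}\le\vol(D)$.
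\end{enumerate}
\end{lemma}

\begin{proof}
Finitely many divisors suffice in each case, so we may work on one $Y_\ell$. If $Z(D,t,y)=\{y\}$, then $M_\ell\cdot\gamma\ge t\mult_y\gamma$ for every curve $\gamma$ through $y$. This gives (1). Part (2) follows from the inequality $M_\ell^{\dim W}\cdot W\ge\eps(M_\ell,y)^{\dim W}\mult_yW$ \cite[Proposition 5.1.9]{Lz}. For (3), intersect $b$ general members of the linear system spanned by the given divisors. Each $W_i$ occurs with multiplicity at least $(\ell\theta)^b$, and the other contributions are nonnegative \cite[Section 12.2]{Fu}. Now take degrees and use the same inequality.
\end{proof}

Let $r=\binom{j+e}{e}$. On the smooth locus, the bundle $\mc{P}^j(\ell D)$ of $j$-jets has rank $r$ and a filtration with quotients $\operatorname{Sym}^i\Omega^1_Y(\ell D)$ for $0\le i\le j$. So the determinant of the $j$-jets of $r$ sections, their \emph{Wronskian}, is a section of
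\begin{equation}\label{det-eq}
\det\mc{P}^j(\ell D)=r\Bigl(\ell D+\frac{j}{e+1}K_Y\Bigr).
\end{equation}
Locally its entries are Hasse derivatives of order at most $j$, so this is valid in every characteristic. The next lemma lowers the multiplicity of a divisor at one point without losing much elsewhere.

\begin{lemma}\label{diff-lem}
Let $z$ be a smooth point with $\eps(D,z)>\eps>0$ and $\eps K_Y\le c_0D$ at $z$. Let $G\in|D|$ satisfy $\mult_zG<t$. Then there is $G'\in|c(1+t/\eps)D|$ missing $z$, where $c$ depends only on $e$ and $c_0$, such that
\[
v(G')\ge v(G)-2t
\]
for every monomial valuation $v$, with weights in $[0,1]$, in local coordinates at a smooth point of $Y$. In particular this holds when $v$ is the multiplicity at a smooth point.
\end{lemma}

\begin{proof}
Write $\ell G=\dv(s)$, and put $j=2t\ell$ and $D'=(2t/\eps)D$. Both $H^0(\ell D')$ and $H^0(\ell(D+D'))$ generate $j$-jets at $z$. Since $\ord_zs<j/2$, the jets of $sH^0(\ell D')$ span a space of dimension $r'\ge\binom{j/2+e}{e}\ge2^{-e}r$. Choose $r$ sections of $\ell(D+D')$ whose jets form a basis at $z$, with $r'$ of them multiples of $s$. Their Wronskian $w$ is nonzero at $z$.

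A derivative of order at most $j$ lowers $v$ by at most $j$, so $v(w)\ge r'\max(v(s)-j,0)$. Thus $2^e\dv(w)/(r\ell)$ satisfies the required inequality. By \eqref{det-eq}, its class is $2^e(D+D'+\frac{2t}{e+1}K_Y)$, which is at most $c(1+t/\eps)D$ at $z$. Add an effective divisor missing $z$.
\end{proof}

From now on we fix a nonprincipal ultrafilter on the positive integers $n$. The words \emph{almost all} and \emph{limit} refer to it. A \emph{constant} is independent of $n$ and $\ell$, and $c$ denotes a positive constant which may change from line to line. For numbers or divisors, $a_n\lesssim b_n$ means that $a_n\le cb_n$ for almost all $n$.

\begin{lemma}\label{gap-lem}
Let $D_n$ be divisors on $Y$ and let $\eps_n>0$. Let $Y_n\subseteq Y$ be $k$-subvarieties whose generic points $y$ are smooth on $Y$. Suppose that $\eps_n\lesssim\eps(D_n,y)$, that $\eps_nK_Y\lesssim D_n$ at $y$, and that for each constant $t$ we have $Z(D_n,t\eps_n,y)\subseteq Y_n$ for almost all $n$. Then there are a constant $t_0$ and fibrations on the $Y_n$, with fiber $W(y)$ through $y$, having the following properties for almost all $n$.
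\begin{enumerate}
\item $Z(D_n,t\eps_n,y)=W(y)$, for any given constant $t\ge t_0$.
\item If $G\in|D_n|$ and $\mult_yG\ge t_0\eps_n$, then $G$ has multiplicity at least $\eps_n$ along $W(y)$.
\item Let $g$ be a semilinear automorphism of an open neighborhood of $y$ in $Y$, preserving $Y_n$. Suppose that for $G\in|D_n|$, the divisors $(g^{\pm1})^*G$ agree near the generic points of $Y_n$ with members of $|cD_n|$, for a given constant $c$. Then $g$ preserves the fibration.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $Z_t(y)=Z(D_n,t\eps_n,y)$. For each constant $t\ge1$ there is a constant $t'\ge t$ such that, whenever $z\in Z_t(y)$ is a generic point of $Y_n$ and $G\in|D_n|$,
\begin{equation}\label{propagate-eq}
\mult_yG\ge t'\eps_n\quad\Longrightarrow\quad\mult_zG\ge t\eps_n .
\end{equation}
Indeed, otherwise Lemma~\ref{diff-lem} gives a member of $|D_n|$ which misses $z$ and has multiplicity at least $(t'-2t)\eps_n/(ct)$ at $y$. For large $t'$ this contradicts $z\in Z_t(y)$.

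The limit of $\dim Z_t(y)$ is nondecreasing in $t$, hence constant for $t\ge t_1$, for some $t_1\ge1$. Fix such a $t$, and let $W$ be a component of $Z_t(y)$ of largest dimension. It is also a component of $Z_{t'}(y)$. A generic point $z$ of $W$ is generic in $Y_n$, since $y\in W\subseteq Y_n$. By \eqref{propagate-eq}, $Z_t(z)$ lies in the base locus defining $Z_{t'}(y)$, whose only component through $z$ is $W$. As $y$ and $z$ are conjugate over $k$, comparing dimensions gives $Z_t(z)=W$. By conjugacy again, $Z_t(y)$ is irreducible, so $Z_t(y)=W$.

Thus $Z_t(y)$ is defined over a purely inseparable extension of $k(y)$, and its Chow coordinates, viewed as functions of $y$, are constant along $Z_t(y)$. It is therefore the fiber of a fibration. Irreducibility shows that it does not depend on $t\ge t_1$. This gives (1), and (2) holds with $t_0=t_1'$. Under the hypothesis of (3) we have $g(Z_{t_0}(y))\subseteq Z_{ct_0}(g(y))$, so $g(W(y))=W(g(y))$.
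\end{proof}

\section{Almost invariant divisors}\label{divisor-sec}

Let $X$ be a system of index $q\ge2$. Put $\beta=N^{q-1}H$ and
\[
A_n=n^{-q}\sum_{|i|\le n}H_i,\qquad \tau_n=\sup\{\tau\le1: A_n+\tau K_X\ge0\}>0 .
\]
Choose a rational $t_n\in(\tau_n/4,\tau_n/2)$, and set $D_n=A_n+t_nK_X$. The canonical term pays for the use of Lemma~\ref{diff-lem}. The point of the next lemma is that it does not make the volume large.

\begin{lemma}\label{Dn-lem}
There is a constant $c$ such that the following hold for large $n$.
\begin{enumerate}
\item $A_n\le2D_n$, and the classes $cA_n\pm\beta$ and $cA_n\pm n\delta$ are ample.
\item $(\sigma^j)^*D_n\le cD_n$ for $|j|\le n$.
\item If $0\le\tau\le1/2$ and $D_n+\tau K_X\ge0$, then $\tau K_X\le3D_n$. In particular, $tK_X\le cD_n$ whenever $0<t<\min(1,\eps(D_n))$.
\item $\vol(D_n)\le c\,n^{2-q}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $A_n+2t_nK_X\ge0$, we have $A_n\le2D_n$. Clearly $t_nK_X\le D_n$. For a curve $\gamma$, the polynomial $j\mapsto H_j\cdot\gamma$ is nonnegative on the integers. By the equivalence of norms on polynomials of degree at most $q$, the number $A_n\cdot\gamma$ is comparable with $\max_in^{i+1-q}|N^iH\cdot\gamma|$, uniformly in $\gamma$ and in large $n$. This gives (1), and shows that $cA_n-(\sigma^j)^*A_n$ is ample for $|j|\le n$. Since $K_X$ is invariant, (2) follows.

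In (3), we have $t_n+\tau\le\tau_n<4t_n$, so $\tau K_X\le3D_n$. For the second assertion, a Wronskian of order $t\ell$ shows that $D_n+\frac t{d+1}K_X\ge0$.

For (4), let $\nu$ be the numerical dimension of $\delta$. Then $1\le\nu<d$, since $H_j^d$ is independent of $j$. Let $M$ be one of the moving parts $M_\ell$ of $D_n$, pulled back to a model dominating $X$. For nef classes in any characteristic, the reverse Khovanskii--Teissier inequality \cite[Theorem 1.1]{JL} reads
\[
(M^d)(H^\nu\cdot H_j^{d-\nu})\le\tbinom d\nu(M^\nu\cdot H_j^{d-\nu})(M^{d-\nu}\cdot H^\nu).
\]
Choose $c_0$ with $K_X\le c_0H$. Then $K_X\le c_0H_j$, and so $M\le A_n+c_0H_j$, for every $j$. Hence
\[
\frac{M^\nu\cdot H_j^{d-\nu}}{H^\nu\cdot H_j^{d-\nu}}\le\frac{((\sigma^{-j})^*A_n+c_0H)^\nu\cdot H^{d-\nu}}{H_{-j}^\nu\cdot H^{d-\nu}}\longrightarrow\Bigl(\frac{2n+1}{n^q}\Bigr)^\nu\qquad(j\to\infty).
\]
Also $A_n$ is a constant multiple of $n\delta$ plus a bounded class, so $M^{d-\nu}\cdot H^\nu\le(A_n+c_0H)^{d-\nu}\cdot H^\nu\le cn^\nu$. Thus $M^d\le cn^{\nu(2-q)}$.
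\end{proof}

\begin{proposition}\label{small-prop}
If $\lim\eps(D_n)=0$, then $X$ is null-covered.
\end{proposition}

\begin{proof}
We drop the subscript from $A_n$ and $D_n$, and choose $\eps$ with $\eps(D)/2<\eps<\eps(D)$. All assertions are for almost all $n$. By Lemma~\ref{Dn-lem}, we may apply Lemma~\ref{gap-lem} to $X$. We obtain a $\sigma$-stable fibration, whose fibers $W(x)$ have positive dimension by Lemma~\ref{seshadri-lem}(1). For generic $x$ it satisfies
\begin{equation}\label{small-eq}
G\in|D|,\quad W(x)\not\subseteq\operatorname{Supp}G\quad\Longrightarrow\quad\mult_xG\le c\eps .
\end{equation}
Let $R\subseteq X\times X$ be the $k$-variety swept out by the sets $W(x)\times W(x)$.

\emph{Step 1. A torus bundle.} By the definition of a system, a suitable multiple of $(\sigma^*-1)^{q-1}H$ and its translates generate a free abelian group $\Lambda\subseteq\Pic X$ of finite rank $\rho$. Write its elements as $\lambda_a$, for $a\in\mb{Z}^\rho$. Numerically they are combinations of $\beta$ and $\delta$. So by Lemma~\ref{Dn-lem}(1), $cA+\lambda_a$ is ample for all $a\in\mb{Q}^\rho$ with maximum norm $|a|\le1$.

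Let $Y^\circ\to X\times X$ be the torsor under $T=\mb{G}_m^\rho$ given by the line bundles $\lambda_a\boxtimes\lambda_a^{-1}$. Let $Y$ be its compactification with fiber $(\mb{P}^1)^\rho$, let $\partial$ be the reduced boundary, and put $e=\dim Y$. Writing $\boxplus$ for the sum of pullbacks from the two factors, we have $K_Y=K_X\boxplus K_X-\partial$. Put $D_Y=D\boxplus D+\partial$. The weight decomposition is
\begin{equation}\label{weight-eq}
H^0(Y,\ell D_Y)=\bigoplus_{|a|\le\ell}H^0(\ell D+\lambda_a)\otimes H^0(\ell D-\lambda_a).
\end{equation}
The diagonal has a canonical lift $\wt\Delta\subseteq Y^\circ$, on which $D_Y$ restricts to $2D$. Call a point of $Y^\circ$ \emph{good} if both of its images in $X$ are generic. Then $\eps K_Y\lesssim D_Y$ at good points.

We claim that for each constant $h$, the space \eqref{weight-eq} generates $\eps\ell/2$-jets simultaneously at any $h$ good points in one fiber over $X\times X$. There is a constant $\eta>0$ such that $A/8+\lambda_a$ is ample for $|a|\le\eta$. By Fujita's vanishing theorem, $\ell A/4+\lambda_a$ is then globally generated for all integral $|a|\le\eta\ell$. Since $D-A/4\ge D/2$, each summand of \eqref{weight-eq} with $|a|\le\eta\ell$ generates $\eps\ell/2$-jets at the given point of $X\times X$. The characters of $T$ with $|a|\le\eta\ell$ generate such jets at any $h$ points of $T$, because $\eps\to0$. This proves the claim.

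Let $Y_n\subseteq Y$ be the preimage of $R$, with generic point $y$ over $(x,x')$. Pulling back divisors from the two factors shows that $Z(D_Y,t\eps,y)$ lies over $W(x)\times W(x)$, for each constant $t$. So Lemma~\ref{gap-lem} gives a fibration on $Y_n$, with fibers $W'(y)$. It is preserved by $T$. Since $\Lambda$ is $\sigma^*$-stable, $\sigma\times\sigma$ lifts to $Y^\circ$, acting on weights by a fixed linear map. By \eqref{weight-eq}, Lemma~\ref{Dn-lem}(2) and Lemma~\ref{gap-lem}(3), this lift also preserves the fibration.

If $W'(y)$ contains $h$ points of $Ty$, then Lemma~\ref{gap-lem}(2) and the claim give $h(\eps\ell/2)^e\le c(t_0\eps\ell)^e$, by counting linear conditions. This fails for a large constant $h$. Hence $W'(y)\cap Ty$ is finite, and $W'(y)$ is generically finite over its image in $X\times X$.

\emph{Step 2. We show that $\dim W'(y)>0$.} By Lemma~\ref{seshadri-lem}(1), it suffices to prove $\eps(D_Y,y)\lesssim\eps$. Suppose that $\eps(D_Y,y)>m\eps$ for a constant $m$. The constants below do not depend on $m$. Put $j=m\eps\ell$ and $r=\binom{j+e}e$. Choose $r$ weight vectors in \eqref{weight-eq} whose $j$-jets form a basis at $y$. Let $V$ be their span, let $w$ be their Wronskian, and put $G=\dv(w)/(r\ell)$. We estimate the multiplicity of $G$ at the point $\wt x\in\wt\Delta$ over $(x,x)$ in two ways.

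The section $w$ is a weight vector. So on $Y^\circ$, the divisor $G$ is pulled back from a divisor on $X\times X$ which misses $(x,x')$ and has class
\[
(D+\tau K_X+\lambda_a)\boxplus(D+\tau K_X-\lambda_a),\qquad \tau=\frac{m\eps}{e+1},\quad|a|\le1.
\]
In particular $cD+\tau K_X\ge0$. As $\tau\to0$, Lemma~\ref{Dn-lem}(3) gives $\tau K_X\le3cD$. Restricting to $\{x\}\times X$ and using \eqref{small-eq}, we get
\begin{equation}\label{upper-eq}
\mult_{\wt x}G\le c\eps .
\end{equation}

Next, let $\wt W\subseteq\wt\Delta$ be the copy of $W(x)$. There is a constant $c_1$ such that a section of $\ell D_Y$ of order $i\ge c_1\eps\ell$ at $\wt x$ has order at least $i/c_1$ along $\wt W$. For otherwise we may apply Lemma~\ref{diff-lem} at a generic point of $\wt W$, with $t=i/(c_1\ell)\ge\eps$, and restrict the result to $\wt\Delta$. After scaling, this gives a member of $|D|$ not containing $W(x)$, with multiplicity at least $(c_1-2)\eps/c$ at $x$. For large $c_1$ this contradicts \eqref{small-eq}.

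Blow up $\wt x$, and fix a point where the strict transform of $\wt W$ meets the exceptional divisor. For $i\ge c_1\eps\ell$, the leading form of a section of order $i$ has multiplicity at least $i/c_1$ at that point. So these forms span at most a fraction $1-\eta_1$ of the forms of degree $i$, for a constant $\eta_1>0$. Let $V_{>i}\subseteq V$ consist of the sections of order greater than $i$ at $\wt x$. Compute $w$ in a basis $s_1,\dots,s_r$ adapted to this filtration. Summing over the multi-indices $\alpha$ of the derivatives, we obtain
\[
\ord_{\wt x}w\ \ge\ \sum_{b=1}^r\ord_{\wt x}s_b-\sum_{|\alpha|\le j}|\alpha|\ \ge\ \sum_{i=0}^j\Bigl(\binom{i+e}e-\codim_VV_{>i}\Bigr).
\]
Every term of the last sum is nonnegative. If $m\ge2c_1$, each term with $i\ge3j/4$ is at least $r/c$. Thus $\mult_{\wt x}G\ge m\eps/c$. Together with \eqref{upper-eq}, this bounds $m$.

\emph{Step 3. Null curves.} Fix one $n$ for which the above holds. Let $R'\subseteq Y^\circ\times Y^\circ$ be the $k$-closure of $(y,y')$, where $y'$ is generic in $W'(y)$. It is stable under $\sigma$ and under the diagonal action of $T$. By Step 1, $k(R')^T$ is finite over the function field of the image of $R'$ in $X^4$. Let $Q$ be the normalization, in $k(R')^T$, of the closure of this image. Then $Q$ is projective, $\sigma$ acts on it, and
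\[
\dim Q=\dim R+\dim W'(y)>\dim R.
\]
Let $p_1,\dots,p_4:Q\to X$ be the projections.

For $\lambda\in\Lambda$, the pullback of $\lambda\boxtimes\lambda^{-1}$ to $Y^\circ$ has a tautological trivialization. The ratio of the two resulting trivializations on $R'$ is $T$-invariant. It therefore defines a divisor
\[
\Xi(\lambda)\sim p_1^*\lambda-p_2^*\lambda-p_3^*\lambda+p_4^*\lambda
\]
on $Q$. The map $\Xi$ is additive and commutes with $\sigma^*$. Since $\Lambda$ is finitely generated, only finitely many prime divisors occur in its image, and some $\sigma^b$ with $b>0$ fixes them all. Thus $\Xi((\sigma^b)^*\lambda-\lambda)=0$. For our generator $\lambda$, the class $(\sigma^b)^*\lambda-\lambda$ is a nonzero multiple of $\delta$, so
\[
p_1^*\delta+p_4^*\delta\equiv p_2^*\delta+p_3^*\delta .
\]
The map $(p_2,p_3)$ takes $Q$ into $R$, so it contracts a curve through a generic point of $Q$. As $\delta$ is nef, both $p_1^*\delta$ and $p_4^*\delta$ vanish on this curve. Since $Q\to X^4$ is finite, one of $p_1,p_4$ is nonconstant on it. Its image is a null curve through a generic point of $X$.
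\end{proof}

Combining this with Lemma~\ref{Dn-lem} and Lemma~\ref{seshadri-lem}(2) gives the following.

\begin{corollary}\label{round-cor}
Let $X$ be a system of positive index which is not null-covered. Then $X$ has index $2$, and
\[
1\lesssim\eps(D_n),\qquad\vol(D_n)\lesssim1,\qquad K_X\lesssim D_n.
\]
Moreover, for almost all $n$, the multiplicities of members of $|D_n|$ at a generic point are bounded by a constant.
\end{corollary}

\section{Automorphisms with a dense orbit}\label{orbit-sec}

The situation of Corollary~\ref{round-cor} does occur for semilinear $\sigma$; see Example~\ref{sakai-ex}. We now exclude it when $\sigma$ is $k$-linear with a dense orbit, using the graphs of the powers of $\sigma$.

In this section $\sigma$ is $k$-linear. Let $(Y,g,D)$ stand for either $(X,\sigma,D_n)$ or $(X\times X,\sigma\times\sigma,D_n\boxplus D_n)$. Put $e=\dim Y$, and let $o(Y)$ be the dimension of the closure in $Y_\Omega$ of the orbit of a generic point $y$.

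\begin{lemma}\label{zero-lem}
Let $X$ be as in Corollary~\ref{round-cor}. For each constant $0<\theta<1$ there is a constant $m$ with the following property for almost all $n$. If the set
\[
\mathfrak G=\{G\in|D|:\mult_{g^a(y)}G\ge\theta\text{ for }0\le a\le m\}
\]
is nonempty, then its members all have multiplicity at least $4^{-e}\theta$ along one subvariety $W$, which contains a generic point of $Y$ and has $\dim W\ge o(Y)$. In particular, $\mathfrak G$ is empty if $o(Y)=e$.
\end{lemma}

\begin{proof}
Let $h$ be a large integer, and put $m=eh$. For $0\le i\le e$, let $S_i$ be the closed subset of the smooth locus given by
\[
S_i=\{z:\mult_{g^a(z)}G\ge4^{-i}\theta\text{ for all }G\in\mathfrak G\text{ and }0\le a\le(e-i)h\}.
\]
Then $y\in S_0$, and $g^b(S_i)\subseteq S_{i+1}$ for $0\le b\le h$. Let $d_i<e$ be the largest dimension of a component of $S_i$ containing a generic point of $Y$. For some $i$ we have $d_i=d_{i+1}$. Let $W$ be such a component of $S_i$, of dimension $d_i$. Then $W,g(W),\dots,g^h(W)$ are components of $S_{i+1}$.

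Let $z\notin S_{i+1}$ be a generic point of $Y$. For some $G\in\mathfrak G$ and $0\le a\le(e-i-1)h$, the divisor $(g^a)^*G$ has multiplicity less than $4^{-i-1}\theta$ at $z$. It has multiplicity at least $4^{-i}\theta$ along each $g^b(W)$. By Lemmas~\ref{Dn-lem}(2) and \ref{diff-lem}, there is $G_z\in|cD|$ missing $z$, with multiplicity at least $4^{-i}\theta/2$ along each $g^b(W)$. Here $c$ does not depend on $h$.

The closures of the $g^b(W)$ are components of the intersection of the $G_z$, because a larger irreducible set would contain such a point $z$. By Lemma~\ref{seshadri-lem}(3), at most $c\theta^{-e}$ of them are distinct. So $W$ is periodic if $h>c\theta^{-e}$, and then $\dim W\ge o(Y)$.
\end{proof}

\begin{proposition}\label{orbit-prop}
Let $X$ be a system of positive index with $\sigma$ $k$-linear. If $o(X)=d$, then $X$ is null-covered.
\end{proposition}

\begin{proof}
Suppose not, so that Corollary~\ref{round-cor} applies. Take $Y=X\times X$. We first show that $o(Y)\le d$. Assume that $o(Y)>d$, and let $\theta>0$ be a small constant. The constants $c$ and $c_1$ below do not depend on $\theta$. Take $m$ from Lemma~\ref{zero-lem}, and put
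\[
j=\theta\ell,\qquad r=\binom{j+2d}{2d},\qquad V=H^0(Y,\ell D),\qquad\mc{P}=\bigoplus_{a=0}^m(g^a)^*\mc{P}^j(\ell D).
\]
Taking jets along orbits maps $V$ to the sections of $\mc{P}$ over the smooth locus. Let $\kappa$ be the rank of $V\to\mc{P}|_y$. For small $\theta$ we have $\kappa\ge r$. By Lemma~\ref{zero-lem}, any sections in the kernel vanish to order $4^{-2d}j$ along one subvariety of codimension at most $d-1$. At a generic point of that subvariety, $V$ generates $\ell/c$-jets. Counting monomials there gives
\begin{equation}\label{rank-eq}
\kappa\ge\theta^{d-1}\ell^{2d}/c .
\end{equation}
This also holds if the kernel is zero.

For $0\le b\le n$, let $\Delta_b\subseteq Y$ be the graph of $\sigma^b$. We claim that vanishing to order $2j$ along $\Delta_b$ imposes at most $c\theta^d\ell^{2d}$ conditions on $V$. At a generic point of $\Delta_b$, choose coordinates of which $d$ define $\Delta_b$. Let $v$ give these weight $1$, and the other $d$ weight $\theta$. Suppose that $G\in|D|$ has $v(G)\ge c_1\theta$, but multiplicity less than $2\theta$ along $\Delta_b$. Lemma~\ref{diff-lem} gives $G'\in|cD|$, not containing $\Delta_b$, with $v(G')\ge(c_1-4)\theta$. Its restriction to $\Delta_b\cong X$ has class at most $cD_n$, by Lemma~\ref{Dn-lem}(2), and multiplicity at least $c_1-4$ at a generic point. For large $c_1$ this contradicts Corollary~\ref{round-cor}. There are at most $c\theta^d\ell^{2d}$ monomials with $v<c_1\theta\ell$, so the claim follows. By \eqref{rank-eq}, we can fix $\theta$ so small that the number of conditions is at most $\kappa/2$.

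Choose a $\kappa$-dimensional subspace $V'\subseteq V$, defined over $k$, which injects into $\mc{P}|_y$. Each summand of $\mc{P}$ is generated at $y$ by its global sections. So we can complete a basis of $V'$ to a basis of $\mc{P}|_y$, using global sections of $\mc{P}$ defined over $k$. Let $w\ne0$ be the determinant. By \eqref{det-eq}, the class of $\dv(w)/(r\ell)$ is at most $c(m+1)D$.

For each $b$, a subspace of $V'$ of dimension at least $\kappa/2$ vanishes to order $2j$ along $\Delta_b$. Since $g(\Delta_b)=\Delta_b$, its image in $\mc{P}$ vanishes to order $j$ there. Hence $w$ has order at least $rj/2$ along \emph{every} $\Delta_b$ with $0\le b\le n$. Restrict to $\{x\}\times X$ for generic $x$. We obtain a member of $|D_n|$ with multiplicity at least $\theta/(c(m+1))$ at each of $x,\sigma(x),\dots,\sigma^n(x)$. This bound is independent of $n$, contradicting Lemma~\ref{zero-lem} for $X$.

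Thus $o(Y)\le d$. A component of the orbit closure of $y$ is invariant under some $g^a$ with $a>0$. It dominates both factors because $o(X)=d$, so it has dimension $d$. Spreading it out over a $k$-variety gives a covering family of $g^a$-invariant subvarieties of $Y$. A general one-parameter subfamily sweeps out a $g^a$-invariant $k$-variety $Z$ of dimension $d+1$, dominating both factors. For generic $x$, the fiber $Z_x\subseteq X$ of the second projection has dimension one and contains a generic point. Its translates $\sigma^{ai}(Z_x)=Z_{\sigma^{ai}(x)}$ all have the same degree. Hence $\delta\cdot Z_x=0$, and $X$ is null-covered after all.
\end{proof}

\section{Towers and open orbits}\label{tower-sec}

To apply Proposition~\ref{orbit-prop} when the exceptional behavior occurs on a fiber, we must pass from the fiber to the total space. The next lemma does this one step at a time. For the N\'eron--Tate pairing and its functorial properties we refer to \cite[Chapter 5]{La}.

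\begin{lemma}\label{height-lem}
Let $\pi:X\to C$ be an equivariant surjective morphism of systems, whose generic fiber is geometrically irreducible of positive dimension. Let $V$ be the normalization of the reduced geometric generic fiber. Suppose that $C$ has index $0$, and that $V$ has index $2$ and is not null-covered. Then $X$ has index $2$.
\end{lemma}

\begin{proof}
Suppose that $X$ has index $q\ge4$, and write
\[
H_j\equiv j^q\alpha_0+j^{q-1}\alpha_1+j^{q-2}\alpha_2+\cdots .
\]
On $V$, the classes $\alpha_0$ and $\alpha_1$ are numerically trivial, and $\alpha_2$ is a nonnegative multiple of the leading class $\delta_V$.

Let $A$ be very ample on $C$, let $s=\dim C$, and let $C_0$ be the curve cut out by $s-1$ generic hyperplane sections. Extend the scalars of $V$ to the algebraic closure of $\Omega(C_0)$. A point $v\in V$ then defines a curve $\bar v\subseteq X_\Omega$ over $C_0$. For a divisor class $\alpha$ on $X$, the function $h_\alpha(v)=(\alpha\cdot\bar v)/\deg(\bar v/C_0)$ is a Weil height.

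We first show that $h_{\alpha_1}$ is unbounded. Let $\Sigma\subseteq X$ be a general complete intersection of dimension $s$. Since $\sigma^*A\equiv A$, the points of $V$ given by $\sigma^j(\Sigma)$ have height
\[
h_{\alpha_1}=\frac{(\alpha_1+jq\alpha_0)\cdot\Sigma\cdot(\pi^*A)^{s-1}}{\deg(\Sigma/C)}.
\]
The coefficient of $j$ is positive, because $\pi^*A$ is nef and big on $\Sigma$, and $\alpha_0$ is nef and nonzero on $\Sigma$.

For a curve $\gamma\subseteq V$, choose a smooth projective surface $S$ mapping to $X_\Omega$ and fibered over a finite cover of $C_0$, with generic fiber the normalization of $\gamma$. Divide intersection numbers on $S$ by the degree of the cover. By the Hodge index theorem, the nef class $\alpha_0$ is a multiple of the fiber on $S$. So $h_{\alpha_0}$ is constant on each curve, and hence equals a constant $u$ on $V$. Moreover $\alpha_0^2=\alpha_0\alpha_1=0$ on $S$. The coefficient of $j^{2q-2}$ in $(H_j^2)_S\ge0$ now gives
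\begin{equation}\label{hodge-eq}
-(\alpha_1^2)_S\le2u\,(\alpha_2\cdot\gamma).
\end{equation}

After scaling $H$, we may represent $\alpha_1$ by a line bundle whose restriction to $V$ is a point $\xi$ of $P=\Pic^0(V)_{\rm red}$. Let $V\to P^\vee$ be the Albanese morphism. For a curve $\gamma$ mapping to $P^\vee$, let $b(\gamma)$ be the N\'eron--Tate self-pairing of the image of $\xi$ in the Jacobian $J(\gamma)$ of its normalization. By the formula of Manin, Faltings and Hriljac \cite{Hr}, $-b(\gamma)$ is the self-intersection of an extension of this class to a $\mb{Q}$-divisor orthogonal to all vertical curves on a regular model. So $b(\gamma)$ is a nonnegative rational number, and $b(\gamma)\le-(\alpha_1^2)_S$ for $\gamma\subseteq V$.

Up to a fixed sign, $b(\gamma)=\langle\psi_\gamma(\xi),\xi\rangle$, where $\psi_\gamma$ is the composite $P\to J(\gamma)\to P^\vee$. On Tate modules, $\psi_\gamma$ is the form given by cup product on $H^1(P^\vee)$ followed by evaluation on $\gamma$. So it depends linearly on the homology class of $\gamma$ in $P^\vee$. For curves on an abelian variety, homological and numerical equivalence agree, by the Lefschetz standard conjecture for abelian varieties \cite[Theorem 2A11]{Kl}. Thus $b(\gamma)=\Theta\cdot\gamma$ for a nef rational class $\Theta$ on $P^\vee$. Like any such class on an abelian variety, $\Theta$ has a semiample representative.

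The pullback of $\Theta$ to $V$ is nonzero. Otherwise, choose $\gamma\subseteq V$ generating $P^\vee$. Then $P\to J(\gamma)$ has finite kernel and $b(\gamma)=0$, so $\xi$ has canonical height zero for an ample class. By the Cauchy--Schwarz inequality, $\langle\,\cdot\,,\xi\rangle$ vanishes on $P^\vee$, and so $h_{\alpha_1}$ is bounded. We have seen that it is not.

By \eqref{hodge-eq}, $c\delta_V-\Theta$ is nef on $V$. So the divisors $D_n$ of the system $V$ satisfy $n\Theta\lesssim D_n$, by Lemma~\ref{Dn-lem}(1). Since $\Theta$ moves, $|D_n|$ has a member with multiplicity at least $n/c$ at a generic point. This contradicts Corollary~\ref{round-cor}.
\end{proof}

\begin{proposition}\label{step-prop}
Let $X$ be a system with $\sigma$ $k$-linear. Then some power of $\sigma$ preserves a fibration $E\ne k(X)$ such that $X/E$ has index $0$.
\end{proposition}

\begin{proof}
We use induction on $d$, over all ground fields at once. Suppose there is no such $E$. Then $X$ has positive index, and so $o(X)>0$.

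We claim that $X$ is null-covered. If $o(X)=d$, this is Proposition~\ref{orbit-prop}. Otherwise, apply the induction hypothesis over $\Omega$ to the normalization of a component of the orbit closure of a generic point. A curve in the generic fiber of the resulting fibration has translates of bounded degree. Such curves are null, and they pass through generic points of $X$.

Repeated use of Lemma~\ref{fibration-lem}(2) never reaches index $0$. So there is a fibration $E\neq k(X)$, stable under a power of $\sigma$, such that $X/E$ has positive index and is not null-covered. Choose one of least transcendence degree. Then $E\ne k$ by the claim, and $X/E$ has index $2$ by Corollary~\ref{round-cor}.

Let $X'\to C$ be as in Lemma~\ref{fibration-lem}(1). By induction there is a fibration $E'\subsetneq E$, stable under a power of $\sigma$, with $C/E'$ of index $0$. Lemma~\ref{height-lem}, applied to $X'/E'\to C/E'$, shows that $X'/E'$ has index $2$. Hence so does $X/E'$. By the minimality of $E$, the system $X/E'$ is null-covered. Now Lemma~\ref{fibration-lem}(2) gives a fiber of index $0$, a contradiction.
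\end{proof}

\begin{corollary}\label{fiber-cor}
Let $\sigma$ be $k$-linear, and let $E\neq k(X)$ be a $\sigma$-stable fibration. If $X/E$ has positive index, then it is null-covered.
\end{corollary}

\begin{proof}
Proposition~\ref{step-prop} and Lemma~\ref{fibration-lem}(1) give equivariant maps $X=X_0\dra\cdots\dra X_s=\spec k$ whose fibers have index $0$. Let $i$ be the last index for which $X/E\dra X_i\otimes\overline E$ is generically finite onto its image. A generic point of $X/E$ lies on a curve $\gamma$ contracted in $X_{i+1}$. The pushforwards to $X_i$ of the translates of $\gamma$ have constant degree. An ample class on $X_i$ pulls back to a big class, so by Kodaira's lemma the translates of $\gamma$ themselves have bounded degree. Thus $\gamma$ is null.
\end{proof}

We can now pass from one automorphism to a group.

\begin{theorem}\label{tower-thm}
Let $k$ be uncountable and algebraically closed. Let $\Gamma$ be a group of quasi-unipotent $k$-automorphisms of a normal projective variety $X$ of positive dimension. Then a subgroup of finite index preserves a fibration $E\ne k(X)$ and acts trivially on the image of $N^1(X)\to N^1(X/E)$. Consequently Theorem~\ref{main-geom}(1) holds.
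\end{theorem}

\begin{proof}
Pass to the subgroup acting trivially on $N^1(X)/3N^1(X)$, whose elements are unipotent on $N^1(X)$. Choose a $\Gamma$-stable fibration $E\ne k(X)$ of largest transcendence degree, and let $U$ be the image of $N^1(X)$ in $N^1(X/E)$. By Kolchin's theorem, $\Gamma$ acts on $U$ through a nilpotent group.

If this group is nontrivial, choose $\sigma\in\Gamma$ with nontrivial central image. Then $X/E$ has positive index $q$ for $\sigma$, so it is null-covered by Corollary~\ref{fiber-cor}. For $g\in\Gamma$, the class $g^*\delta=N^q(g^*H)$ has the same null curves as $\delta$. So the fibration $E^+$ of Lemma~\ref{fibration-lem}(2) is $\Gamma$-stable, contrary to the choice of $E$. The last assertion follows by induction, using Lemma~\ref{fibration-lem}(1).
\end{proof}

\begin{theorem}\label{open-thm}
Let $k$ be uncountable and algebraically closed, and let $\Gamma$ be a group of quasi-unipotent $k$-automorphisms of a projective variety $X$. Then the set of points with dense $\Gamma$-orbit is open.
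\end{theorem}

\begin{proof}
We use induction on $\dim X$, and may assume that $\dim X>0$ and that some $x_0\in X(k)$ has a dense orbit. The statement is unaffected by passing to a subgroup of finite index or by an equivariant birational morphism. So by Theorem~\ref{tower-thm} and Lemma~\ref{fibration-lem}(1), we may assume there are an equivariant surjective morphism $\pi:X\to C$ with $\dim C<\dim X$, and an ample $H$ on $X$ whose numerical class on the generic fiber is $\Gamma$-invariant.

By induction, the points of $C$ with dense orbit form an open set $C^\circ$, which contains $b_0=\pi(x_0)$. Every invariant closed subscheme $Z\subseteq X$ is flat over $C^\circ$, since its nonflat locus in $C$ is a proper closed invariant subset. In particular this holds for $X$.

Each $g\in\Gamma$ gives an isomorphism $X_{b_0}\to X_{g(b_0)}$. Its graph has Hilbert polynomial $\chi(X_{b_0},m(H+g^*H))$. By flatness this can be computed on the generic fiber, so it is independent of $g$. The isomorphisms $X_{b_0}\to X_b$ with this Hilbert polynomial, for $b\in C^\circ$, form a scheme of finite type over $C^\circ$. Let $\mc{G}$ be the closure of the image of $\Gamma$ in it.

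Let $Z\subseteq X$ be closed and invariant. The pairs $(\phi,z)\in\mc{G}\times_CZ$ with $\phi^{-1}(z)\notin Z$ form an open set. Its image in $\mc{G}$ is open by flatness and misses $\Gamma$, so it is empty. Hence $\phi(x_0)\in Z$ forces $x_0\in Z$, and so $Z=X$. Thus every point of the dense constructible set $\{\phi(x_0):\phi\in\mc{G}\}$ has a dense orbit. This set contains a nonempty open set $O$. Every dense orbit meets $O$, so the points with dense orbit are exactly those of the open set $\Gamma O$.
\end{proof}

\section{Summary theorem and examples}\label{summary-sec}

In this section $k$ is arbitrary. The remaining step is to descend from a large field, by an argument in the spirit of Irving and Small \cite{IS}.

\begin{theorem}\label{DM-thm}
Let $k$ be any field, let $X$ be a projective $k$-scheme with automorphism $\sigma$, and let $\mc{L}$ be $\sigma$-ample. Then $B=B(X,\mc{L},\sigma)$ satisfies the DM-equivalence.
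\end{theorem}

\begin{proof}
Suppose first that $k$ is uncountable and algebraically closed. If a subvariety $Z$ is invariant under $\sigma^m$, then $\mc{L}_m|_Z$ is $\sigma^m$-ample, so $\sigma^m|_Z$ is quasi-unipotent \cite[Theorem 1.2]{Ke}. By Theorem~\ref{open-thm}, the points with dense orbit in $Z$ form an open set. This says that $(X,\sigma)$ is \emph{ordinary} in the sense of \cite[Definition 4.3]{BRS}. By \cite[Theorem 8.1]{BRS}, $B$ then satisfies the DM-equivalence; that implication holds in any characteristic.

In general, let $k'$ be an uncountable algebraically closed extension of $k$. Every coherent sheaf on $X_{k'}$ has a left resolution by sheaves pulled back from $X$, so $\mc{L}$ remains $\sigma$-ample. Hence $B\otimes k'$ is noetherian \cite[Theorem 1.2]{Ke} and satisfies the DM-equivalence. In particular $B$ is noetherian. A locally finite $\mb{N}$-graded noetherian algebra is Jacobson and satisfies the Nullstellensatz \cite[Theorem 0.4]{ASZ}. So locally closed primes of $B$ are primitive, and primitive ideals are rational \cite[Lemma II.7.15]{BG}.

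Let $P$ be a rational prime, put $A=B/P$, and let $Q$ be its Goldie quotient ring, with center $F$. The ring $Q\otimes k'$ is the Ore localization of $A'=A\otimes k'$ at the regular elements of $A$, so it is noetherian. Its ideals correspond to those of $F\otimes k'$. Since $F/k$ is algebraic, $Q\otimes k'$ has finitely many primes, and each factor is a simple ring $Q\otimes_Fk'$ with center $k'$. Their contractions $P_1,\dots,P_s$ to $A'$ are therefore rational primes. They have nilpotent intersection, and $P_i\cap A=0$.

Each $P_i$ is locally closed. So the intersection of the primes strictly above $P_i$ generates the unit ideal in the simple localization of $A'/P_i$. It therefore contains a regular element $a_i$ of $A$. Now let $\mathfrak q$ be a nonzero prime of $A$. An ideal of $A'$ maximal among those contracting to $\mathfrak q$ is prime, and it strictly contains some $P_i$. Thus $\mathfrak q$ contains the nonzero element $a_1\cdots a_s$, and $P$ is locally closed.
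\end{proof}

We end with two examples illustrating the geometric results.

\begin{example}
Let $C$ be a complex elliptic curve, let $a\in C$, and let
\[
\sigma(x_1,\dots,x_d)=(x_1+a,\ x_2+x_1,\ \dots,\ x_d+x_{d-1})
\]
on $C^d$. The index is $2d-2$, so for $d\ge2$ no power of $\sigma$ lies in an algebraic group of automorphisms. A tower as in Theorem~\ref{main-geom} is obtained by repeatedly forgetting the last coordinate. By contrast, $(x,y)\mapsto(2x+y,x+y)$ on $C^2$ has a dense orbit and a dense set of periodic points. So Theorem~\ref{open-thm} needs quasi-unipotence.
\end{example}

\begin{example}\label{sakai-ex}
Let $X$ be the blowup of $\mb{P}^2$ at the generic configuration of nine points, over the algebraic closure of the function field of the complex configuration space. A nontrivial translation in the affine Weyl group of type $E_8$ acts semilinearly on $X$; this is the elliptic Painlev\'e equation \cite{Sa}. The index is $2$, and $\delta$ is a multiple of $-K_X$. The only null curve is the cubic through the nine points. So the exceptional case of Corollary~\ref{round-cor} occurs, and Proposition~\ref{step-prop} fails for semilinear maps.
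\end{example}

On the total space of this family, the map of Example~\ref{sakai-ex} is birational of dynamical degree one. It shows that our method, which rules out such fibers, does not extend as it stands to birational maps. The following remains outside our results; in characteristic $0$, its second half is a conjecture of Bell and Ghioca \cite{BGh}.

\begin{question}\label{question}
Let $S$ be a finitely generated commutative algebra over an arbitrary field. Does $S[t,t^{-1};\sigma]$ satisfy the DM-equivalence whenever it has finite GK-dimension? More generally, if a birational map of dynamical degree one has no nonconstant invariant rational function, do its proper invariant subvarieties all lie in one proper closed subset?
\end{question}

\end{document}
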